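\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\irr}{\mathrm{irr}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\title[Bounded classes on compactified moduli spaces]{Bounded classes and simplicial volume for compactified moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the quotient of the mapping class group by the $k$-th powers of all Dehn twists. It is the fundamental group of the Deligne--Mumford space $\M_{g,n}$ with an orbifold structure of order $k$ along the boundary. For sufficiently divisible $k$ we prove that every real cohomology class of degree two of this group is bounded, and that the orbifold has positive simplicial volume, with a lower bound in terms of the Weil--Petersson volume. The proof uses families of Prym varieties which do not degenerate at any stable curve. These families also show that smooth finite covers of the orbifold are K\"ahler hyperbolic and have finitely many rational points.
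\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be an oriented surface of genus $g$ with $n$ labelled punctures, such that $2g-2+n>0$ and
\begin{equation}
D:=3g-3+n\geq 1.
\end{equation}
Its pure mapping class group $\Gamma$ is the orbifold fundamental group of the moduli space ${\mathcal M}_{g,n}$. The Deligne--Mumford compactification $\M_{g,n}$ has complex dimension $D$. It carries the Hodge class $\lambda$, the cotangent classes $\psi_i$, and the class $\kappa=\kappa_1$, which is the push-forward of $\psi_{n+1}^2$ from $\M_{g,n+1}$. All classes and integrals are taken in the orbifold sense.

By a {\em curve} on $S$ we mean a non-contractible simple closed curve. It is {\em peripheral} if it bounds a once-punctured disc, and {\em essential} otherwise. The {\em type} of a curve is its $\Gamma$-orbit. Non-separating curves form the type $\irr$. A curve which cuts off a subsurface of genus $h$ with the punctures $I\subset[n]=\{1,\dots,n\}$ has type $(h,I)=(g-h,I^c)$. For an essential type $\tau$ we denote by $\Delta_\tau$ the class of the corresponding boundary divisor, and by $\delta$ the sum of these classes. For the peripheral types we put $\Delta_{(0,\{i\})}=\psi_i$.

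\begin{theorem}[\cite{AC,Cor,ACG}]\label{TA}
The classes $\kappa$ and $\Delta_\tau$ span $H^2(\M_{g,n},\R)$. The class $\kappa$ is ample, and
\begin{equation}\label{mum}
12\lambda=\kappa-\sum_{i=1}^n\psi_i+\delta.
\end{equation}
\end{theorem}

For an integer $k\geq1$, let $\M_{g,n}[k]$ be the orbifold obtained from $\M_{g,n}$ by adjoining, in every chart, a $k$-th root of the smoothing parameter of each node. It has the same real cohomology as $\M_{g,n}$. By van Kampen's theorem its fundamental group is
\begin{equation}
Q_k=\Gamma/\langle T_c^k \mid c \text{ essential}\rangle,
\end{equation}
where $T_c$ is the Dehn twist along $c$. Thus we have maps
\begin{equation}\label{comp}
H_b^*(Q_k,\R)\longrightarrow H^*(Q_k,\R)\longrightarrow H^*(\M_{g,n},\R),
\end{equation}
where $H_b^*$ denotes bounded cohomology \cite{Gr1}. The second map is injective in degree two. We say that a class $\alpha$ on $\M_{g,n}$ is {\em bounded at level $k$} if it lies in the image of the composition \eqref{comp}. In this case $\|\alpha\|_k$ denotes the infimum of the sup norms of the cocycles which represent it. Such a class is also bounded at every multiple of $k$, and its norm does not increase.

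A basic source of bounded classes is the symplectic group.

\begin{theorem}[\cite{Tu,DT}]\label{TB}
The first Chern class of flat real symplectic bundles of rank $2r$ is represented by a cocycle on the discrete group $\mathrm{Sp}(2r,\R)$ with sup norm at most $r/4$.
\end{theorem}

In particular, $\lambda$ is a bounded class of $\Gamma$. This does not give a bounded class of $Q_k$, because a non-separating Dehn twist has infinite order on the homology of the surface. The passage to $Q_k$ is needed for questions about simplicial volume, since classes of top degree vanish on the open moduli space. Apart from a few small cases, the simplicial volumes of ${\mathcal M}_{g,n}$ and $\M_{g,n}$ themselves are zero \cite{Ji}. Our main theorem shows that the situation changes once the orbifold structure along the boundary is deep enough.

\begin{theorem}\label{MT}
There is an integer $k_0=k_0(g,n)$ such that the following holds for every multiple $k$ of $k_0$.
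\begin{enumerate}
\item Every class in $H^2(\M_{g,n},\R)$ is bounded at level $k$.
\item There is a family of polarized abelian varieties over the whole of $\M_{g,n}[k]$ whose Hodge line bundle is ample.
\item For every closed oriented manifold $X$ of real dimension $2D$ and every orbifold map $f\colon X\to\M_{g,n}[k]$, the simplicial volume of $X$ satisfies
\begin{equation}\label{sv}
\|X\|\geq \frac{|\deg f|}{2\left(3g-3+\frac32 n\right)^{D}}\int_{\M_{g,n}}\kappa^D .
\end{equation}
\end{enumerate}
\end{theorem}

The integral in \eqref{sv} is positive. In this sense the orbifold $\M_{g,n}[k]$ has positive simplicial volume. For $n=0$ the bound is at least $|\deg f|\,C^{-g}(2g)!$ with an absolute constant $C$, see Section \ref{WP}.

An integral class whose real image is bounded has a bounded integral representative \cite{Fr}. Hence the first part of the theorem has a purely group-theoretic form.

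\begin{corollary}\label{C1}
For $k$ as in Theorem \ref{MT} we have $H^2(Q_k,\R)\cong H^2(\M_{g,n},\R)$, and the map $H^2_b(Q_k,\R)\to H^2(Q_k,\R)$ is surjective. Every central extension of $Q_k$ by $\Z$ has a bounded Euler class.
\end{corollary}

The second part has consequences for finite covers, such as the smooth covers with non-abelian level structure \cite{Lo,BP} of sufficiently divisible level.

\begin{corollary}\label{C2}
Let $k$ be as in Theorem \ref{MT}, and let $X$ be a smooth connected projective variety with a finite morphism to $\M_{g,n}[k]$. Then $X$ is K\"ahler hyperbolic in the sense of \cite{Gr2}, and its universal cover is Stein. If $X$ is defined over a number field $K$, then $X(K)$ is finite.
\end{corollary}

The groups $Q_k$ have mostly been studied through quantum representations. Funar and Pitsch \cite{FP} considered the bounded classes of degree two defined by the non-unitary ones. Deroin and March\'e \cite{DM} showed that the corresponding Toledo invariants form cohomological field theories, and computed them for the Fibonacci representations. Eyssidieux and Funar \cite{EF} applied quantum representations to the holomorphic convexity of universal covers of related orbifolds. The general problem of when a quotient of a bounded central extension remains bounded was posed by Fournier-Facio, Mangioni, and Sisto \cite{FMS}, with a view to quotients of mapping class groups. Corollary \ref{C1} solves it for the quotients $Q_k$ with $k$ sufficiently divisible.

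We use finite covers of $S$ instead of quantum representations. Covers whose homology is not generated by lifts of simple curves were found by Koberda and Santharoubane \cite{KS}. With rational coefficients they were constructed by Malestein and Putman \cite{MP} for punctured surfaces, and by Klukowski \cite{Kl} for closed ones. Proposition \ref{exist} is a version of these results, and its key device, a central element which is a power of every relevant loop, is due to Malestein and Putman. The relation between such covers and compact limits of Prym varieties goes back to Beauville \cite{Be}. What we add is that the Hodge classes of the resulting families span $H^2(\M_{g,n},\R)$ and approximate $\kappa$.

Theorem \ref{MT} implies that all polynomials in divisor classes are bounded at level $k$. We do not prove this for the remaining tautological classes, and we do not treat large $k$ which are not multiples of $k_0$.

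In Section \ref{S1} we construct the covers and compute the Hodge classes of their Prym varieties. Section \ref{S2} contains the proofs of Theorem \ref{MT} and Corollary \ref{C2}, and the comparison with Weil--Petersson volumes. A lemma on unipotent representations of surface groups is proved in Appendix \ref{AAA}.

\section{Prym towers}\label{S1}

Let $S'\to S$ be a finite covering and let $c$ be a curve on $S$. An {\em elevation} of $c$ is a connected component $c'$ of its preimage. We denote by $e(c')$ the degree of $c'\to c$. A {\em Prym tower} is a sequence of connected finite coverings
\begin{equation}
\xi=(S''\to S'\to S)
\end{equation}
in which $S''\to S'$ has degree two, is trivial around every puncture of $S'$, and is non-trivial over every elevation of every essential curve of $S$. Its degree $d$ is the degree of $S'\to S$. We call $\xi$ {\em dyadic} if $d$ and all the numbers $e(c')$ are powers of two.

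\begin{lemma}\label{central}
Let $F$ be a closed oriented surface of genus at least two. There are a finite $2$-group $P$, a central element $z\in P$ of order two, and a homomorphism $u\colon\pi_1(F)\to P$ such that $z$ is a power of $u(x)$ whenever $x$ has a non-zero class in $H_1(F,\F_2)$.
\end{lemma}

\begin{proof}
Fix a non-zero $v\in H_1(F,\F_2)$ and put
\begin{equation}
A_v=\{\chi\in H^1(F,\F_2)\mid \chi(v)=1\}.
\end{equation}
Join two elements of $A_v$ by an edge if their cup product vanishes. We claim that this graph is connected. Let $w$ be the Poincar\'e dual of $v$, and let $\chi,\chi'\in A_v$. The equations
\begin{equation}
\eta\cup\chi=\eta\cup\chi'=0,\qquad \eta\cup w=1
\end{equation}
have a solution $\eta$ unless $w$ lies in the span of $\chi$ and $\chi'$. The cup product is alternating, so $w\notin A_v$, and the only exceptional case is $\chi'=\chi+w$. Since $A_v$ has more than two elements, the claim follows.

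Choose a walk $\chi_1,\dots,\chi_N$ which visits all of $A_v$. Repetitions are allowed, because $\chi\cup\chi=0$. We may therefore take $N$ to be a power of two, the same for all $v$. By Lemma \ref{unip} there is a homomorphism $u_v$ from $\pi_1(F)$ to the group $U$ of unipotent upper triangular matrices of size $N+1$ over $\F_2$, with superdiagonal $\chi_1,\dots,\chi_N$. In characteristic two we have
\begin{equation}
u_v(x)^N=1+(u_v(x)-1)^N=1+\chi_1(x)\cdots\chi_N(x)\,E,
\end{equation}
where $E$ is the matrix unit in the upper right corner. The set $A_v$ spans $H^1(F,\F_2)$. So the coefficient of $E$ equals one exactly when the class of $x$ is $v$.

The product $\prod_{v\neq0}U$ contains the central subgroup $Z=\prod_{v\neq 0}\langle 1+E\rangle$. Let $Z_0\subset Z$ consist of the elements with an even number of non-trivial components. We take $P=(\prod_{v\neq 0} U)/Z_0$, the homomorphism $u=(u_v)_v$, and the non-trivial element $z$ of $Z/Z_0$. Then $u(x)^N=z$ for every $x$ with non-zero class.
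\end{proof}

\begin{proposition}\label{exist}
Dyadic Prym towers exist.
\end{proposition}

\begin{proof}
Let $S_1\to S$ be the Galois covering with group $A=H_1(S,\F_2)$. We first check that every elevation of an essential curve $c$ is non-separating in $S_1$. If $c$ is non-separating, its elevations are non-separating in any finite covering. Indeed, after filling in the punctures, their rational homology classes push forward to non-zero multiples of $[c]$.

Suppose that $c$ separates $S$ into two sides, and let $A_1,A_2\subset A$ be the images of their homology. Each $A_i$ is strictly larger than $\langle[c]\rangle$. For a side of positive genus this is shown by a non-separating curve. A side of genus zero has at least two punctures, and a loop around one of them is not in $\langle[c]\rangle$. Hence all vertices of the dual graph of the preimage of $c$ have valence $[A_i:\langle[c]\rangle]\geq2$, and this graph contains a cycle. The group $A$ is transitive on the edges, so every edge lies on a cycle. This proves the assertion.

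In particular, $S_1$ has positive genus. If its genus is at least two, put $S_2=S_1$. Otherwise $S_1$ is a torus with at least two punctures, and we let $S_2$ be its covering with group $H_1(S_1,\F_2)$. This covering is ramified at the punctures, so again the genus of $S_2$ is at least two.

Let $F$ be the closed surface obtained by filling in the punctures of $S_2$, and apply Lemma \ref{central}. Let $S''$ and $S'$ be the coverings of $S_2$ given by the kernels of the maps from $\pi_1(S_2)$ to $P$ and to $P/\langle z\rangle$. An elevation to $S_2$ of an essential curve is non-zero in $H_1(F,\F_2)$. Its order in $P$ is therefore twice its order in $P/\langle z\rangle$. A peripheral loop of $S_2$ is trivial in $P$. Thus $S''\to S'\to S$ is a Prym tower. It is dyadic, being a composition of Galois coverings of $2$-power degree.
\end{proof}

For a Prym tower $\xi$ of degree $d$ and a curve $c$ we put
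\begin{equation}\label{bdef}
b_\xi(c)=\frac{\epsilon(c)}{d}\sum_{c'}\frac1{e(c')}>0,\qquad
\epsilon(c)=\begin{cases}1/2&\text{for essential } c,\\ 1&\text{for peripheral } c,\end{cases}
\end{equation}
where the sum is over the elevations of $c$ to $S'$. The group $\Gamma$ acts with finite orbits on the isomorphism classes of Prym towers. Let $\beta_\xi(\tau)$ be the mean of $b_{\xi'}(c)$ over the towers $\xi'$ in the orbit of $\xi$, for a curve $c$ of type $\tau$. It does not depend on the choice of $c$. Consider the class
\begin{equation}\label{Ldef}
L_\xi=\kappa-\sum_\tau\beta_\xi(\tau)\,\Delta_\tau .
\end{equation}

\begin{proposition}\label{hodge}
Let $\xi$ be a Prym tower. For all sufficiently divisible $k$, a positive rational multiple of $L_\xi$ is the Hodge class of a family of polarized abelian varieties over $\M_{g,n}[k]$. The class $L_\xi$ is bounded at level $k$, and
\begin{equation}\label{norm}
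\|L_\xi\|_k\leq 3g-3+\tfrac32n.
\end{equation}
\end{proposition}

\begin{proof}
{\em The family.} Consider the group of isotopy classes of homeomorphisms of the tower which cover elements of $\Gamma$. Its image in $\Gamma$ has finite index. Its kernel is a finite group of deck transformations, which acts faithfully on $H_1(S'',\F_3)$. Hence some torsion-free subgroup $\Gamma'\subset\Gamma$ of finite index $r$ lifts to this group. We may assume that the lifts fix all punctures.

The corresponding \'etale cover $Y\to{\mathcal M}_{g,n}$ carries a tower of families of smooth pointed curves ${\mathcal C}''\to{\mathcal C}'\to{\mathcal C}$. The first map is an \'etale double cover. If $g'$ is the genus of $S'$, its Prym varieties have dimension
\begin{equation}\label{dim}
g'-1\leq \tfrac d2(2g-2+n).
\end{equation}
Taking the product over the fibres of $Y\to{\mathcal M}_{g,n}$, we obtain a family ${\mathcal A}$ of polarized abelian varieties of dimension $r(g'-1)$ over ${\mathcal M}_{g,n}$.

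{\em Extension to the boundary.} Let $c$ be an essential curve. A suitable power of $T_c$ lies in $\Gamma'$ and lifts to a product of powers of the twists along the elevations $c''$ of $c$ to $S''$. By the definition of a Prym tower, the involution of $S''$ preserves each $c''$ together with its orientation. So $[c'']$ is orthogonal to the anti-invariant homology, and the twist along $c''$ acts trivially on it. The same applies to all conjugates of $T_c$. Therefore $T_c$ has finite order in the monodromy of ${\mathcal A}$.

There are finitely many types of curves, so the monodromy factors through $Q_k$ for sufficiently divisible $k$. In a chart of $\M_{g,n}[k]$ the period map is then a single-valued holomorphic map from the complement of a divisor to the Siegel space. We realize this space as a bounded convex domain. The map extends across the divisor by Riemann's theorem, and takes values in the open domain by the maximum principle. Thus ${\mathcal A}$ extends to $\M_{g,n}[k]$.

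{\em The Hodge class.} We claim that
\begin{equation}\label{lamA}
\lambda({\mathcal A})=\frac{rd}{12}\,L_\xi .
\end{equation}
By Theorem \ref{TA} both sides are divisor classes. Such classes are detected by complete intersections of ample divisors. It is therefore enough to compare degrees on a smooth complete curve $B\to\M_{g,n}$ which meets the interior. After a finite base change we may assume that $B$ lifts to $\M_{g,n}[k]$, that the pull-back of $Y$ splits into $r$ sheets, and that on each sheet the tower extends to a tower of admissible covers of stable pointed curves \cite{ACG}. All preimages of the marked points are marked.

Fix a sheet. We use one prime and two primes for the degrees of the classes of ${\mathcal C}'$ and ${\mathcal C}''$, and write $\psi',\psi''$ for the sums of their cotangent classes. The logarithmic dualizing sheaves pull back to each other, so $\kappa'=d\deg\kappa$ and $\kappa''=2\kappa'$. A marked point of ${\mathcal C}'$ with ramification index $e$ over the $i$-th point contributes $e^{-1}\deg\psi_i$ to $\psi'$. It has two unramified preimages in ${\mathcal C}''$, so $\psi''=2\psi'$.

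Consider a node of ${\mathcal C}$ with local equation $xy=s^t$, where $s$ is a coordinate on $B$, and with vanishing cycle $c$. It contributes $t$ to the degree of $\Delta_\tau$, where $\tau$ is the type of $c$. The nodes of ${\mathcal C}'$ above it correspond to the elevations $c'$, and contribute $t/e(c')$ to $\delta'$. Each of them has a single preimage in ${\mathcal C}''$, which contributes $t/(2e(c'))$ to $\delta''$. Hence $\delta''=\delta'/2$.

The Hodge bundle of the Prym family is the anti-invariant part of the Hodge bundle of ${\mathcal C}''$. By \eqref{mum} its degree is
\begin{equation}
\lambda''-\lambda'=\frac1{12}\left(\kappa'-\psi'-\frac12\delta'\right).
\end{equation}
Let us sum over the sheets. At a given node or marked point, the $r$ towers run through the $\Gamma$-orbit of $\xi$ with equal multiplicities. With \eqref{bdef} this gives \eqref{lamA}.

Finally, Theorem \ref{TB} gives $\|\lambda({\mathcal A})\|_k\leq r(g'-1)/4$. Together with \eqref{dim} and \eqref{lamA} this proves \eqref{norm}.
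\end{proof}

\section{Bounded classes}\label{S2}

\subsection{Twisting by groups of odd order}

Let $\xi$ be a dyadic Prym tower, and let $\rho$ be a homomorphism from $\pi_1(S)$ to a finite group of odd order. We denote by $\xi^\rho$ the tower obtained by taking the fibre products of $S''$ and $S'$ with the covering defined by $\ker\rho$. These fibre products are connected, since the degrees are coprime.

Let $m$ be the order of $\rho(c)$. Above an elevation $c'\subset S'$ there are $|\mathrm{im}\,\rho|/m$ new elevations, and each covers $c'$ with the odd degree $m$. It follows that $\xi^\rho$ is a Prym tower, and
\begin{equation}\label{twist}
b_{\xi^\rho}(c)=m^{-2}\,b_\xi(c).
\end{equation}

From now on we fix a dyadic Prym tower $\xi_0$ and write $\beta_\tau=\beta_{\xi_0}(\tau)>0$. Let $\ell$ be an odd prime. Let $R$ be a non-empty set of homomorphisms from $\pi_1(S)$ to a finite group of exponent $\ell$, invariant under the automorphisms of $\pi_1(S)$ which represent elements of $\Gamma$. Denote by $P_\tau(R)$ the proportion of $\rho\in R$ which are trivial on a given curve of type $\tau$.

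Let $L(R)$ be the mean of the classes $L_{\xi^\rho}$, where $\xi$ runs through the orbit of $\xi_0$ and, independently, $\rho$ runs through $R$. The distribution of $\xi^\rho$ is $\Gamma$-invariant. So \eqref{Ldef} and \eqref{twist} give
\begin{equation}\label{LR}
\begin{split}
L(R)&=\kappa-\sum_\tau\beta_\tau\left(\ell^{-2}+(1-\ell^{-2})P_\tau(R)\right)\Delta_\tau\\
&=L_{\xi_0}+(1-\ell^{-2})\sum_\tau\beta_\tau\left(1-P_\tau(R)\right)\Delta_\tau .
\end{split}
\end{equation}

We apply this to the Heisenberg group of order $\ell^3$ and exponent $\ell$. Let $\zeta$ generate its centre, and put
\begin{equation}
x=\ell^{-2},\qquad q_h=\frac{1-x^h}{\ell}.
\end{equation}
A product of $h$ commutators is a power of $\zeta$, whose exponent is a non-degenerate bilinear form on $\F_\ell^{2h}\times\F_\ell^{2h}$. For independent uniformly distributed arguments it therefore equals $\zeta^t$ with probability
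\begin{equation}\label{ph}
p_h(t)=q_h+x^h\,{\bf 1}_{t=0}.
\end{equation}
This formula also holds for $h=0$.

For $a\in\F_\ell^n$ and $I\subset[n]$ we write $a_I=\sum_{i\in I}a_i$. Let $R_{\ell,a}$ be the set of homomorphisms to the Heisenberg group which send the loop around the $i$-th puncture to $\zeta^{a_i}$. It is invariant, and it is non-empty unless $g=0$ and $a_{[n]}\neq0$. From the standard presentation of $\pi_1(S)$ we find
\begin{equation}\label{prob}
P_{(h,I)}(R_{\ell,a})=\frac{p_h(a_I)\,p_{g-h}(a_{I^c})}{p_g(a_{[n]})},\qquad
P_\irr(R_{\ell,a})=\frac{p_{g-1}(a_{[n]})}{\ell^3\,p_g(a_{[n]})}.
\end{equation}

\begin{proposition}\label{span}
The classes $L_\xi$ of all Prym towers span $H^2(\M_{g,n},\R)$.
\end{proposition}

\begin{proof}
Let $\varphi$ be a linear functional which vanishes on all $L_\xi$, and put $y_\tau=\beta_\tau\varphi(\Delta_\tau)$. By \eqref{LR},
\begin{equation}\label{rel0}
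\sum_\tau y_\tau\left(1-P_\tau(R)\right)=0
\end{equation}
for every $R$ as above. We show that all $y_\tau$ vanish.

For $g>0$, take the set of homomorphisms to $\Z/3$ which vanish on the peripheral loops. They vanish on all separating curves, so \eqref{rel0} gives $y_\irr=0$. Next, from \eqref{prob} we obtain
\begin{equation}\label{rel}
\sum_{(h,I)}y_{(h,I)}\left(p_g(a_{[n]})-p_h(a_I)\,p_{g-h}(a_{I^c})\right)=0,
\end{equation}
where each type is counted once. This holds for all odd primes $\ell$ and all $a\in\F_\ell^n$, since every bracket vanishes when $R_{\ell,a}$ is empty.

By \eqref{ph}, the left hand side of \eqref{rel}, as a function of $a$, is a linear combination of indicator functions of subspaces. These are $W_I=\{a_I=0\}$ for $I\subset[n]$, and $W_I\cap W_{I^c}$ for the partitions of $[n]$ into two non-empty parts. They are pairwise distinct. For large $\ell$ none of them is covered by those which do not contain it, so their indicator functions are linearly independent.

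Let $I$ be a non-empty proper subset of $[n]$. The coefficients of $W_I$ and of $W_I\cap W_{I^c}$ give
\begin{equation}
\sum_{h=0}^g y_{(h,I)}\,(x^h-x^g)=0,\qquad \sum_{h=0}^g y_{(h,I)}=0 .
\end{equation}
The first identity holds for infinitely many $x$. Hence $y_{(h,I)}=0$ for all $h$.

It remains to consider the types $(h,\emptyset)$. For $n>0$ the coefficient of $W_{[n]}$ gives
\begin{equation}
\sum_{h=1}^g y_{(h,\emptyset)}\,(x^{g-h}-x^g)=0.
\end{equation}
For $n=0$ the bracket in \eqref{rel} equals $(\ell-1)q_hq_{g-h}$, so that
\begin{equation}
\sum_{1\leq h\leq g/2}y_{(h,\emptyset)}\,(1-x^h)(1-x^{g-h})=0 .
\end{equation}
In both cases the polynomials in $x$ are linearly independent, and the remaining $y_\tau$ vanish.

Since $\beta_\tau>0$, we have $\varphi(\Delta_\tau)=0$ for all $\tau$. Then $\varphi(\kappa)=\varphi(L_{\xi_0})=0$, and $\varphi=0$ by Theorem \ref{TA}.
\end{proof}

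\begin{proposition}\label{limit}
The class $\kappa$ is a limit of rational convex combinations of the classes $L_\xi$.
\end{proposition}

\begin{proof}
Let $\ell>n$. For $g=0$ take $a=(1,\dots,1,1-n)$. Then $a_{[n]}=0$ and $a_I\neq0$ for all non-empty proper $I$, so all $P_\tau(R_{\ell,a})$ vanish.

For $g>0$ take $a=(1,\dots,1)$. A side of genus zero of a curve contains a puncture. Hence both factors in the numerator of $P_{(h,I)}$ in \eqref{prob} are at most $2/\ell$, while $p_g\geq1/(2\ell)$. Thus $P_\tau(R_{\ell,a})\leq8/\ell$ for all $\tau$.

In both cases \eqref{LR} shows that $L(R_{\ell,a})\to\kappa$ as $\ell\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{MT}}

\begin{proof}[Proof of Theorem \ref{MT}]
By Proposition \ref{span} we can choose finitely many Prym towers whose classes span $H^2(\M_{g,n},\R)$. The class $\kappa$ is ample, and ampleness is an open condition. So Proposition \ref{limit} provides a rational convex combination $L$ of finitely many further classes $L_\xi$ such that $L$ is ample and
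\begin{equation}\label{half}
\int_{\M_{g,n}}L^D\geq\frac12\int_{\M_{g,n}}\kappa^D .
\end{equation}
Choose $k_0$ so that Proposition \ref{hodge} applies to all these towers for every multiple $k$ of $k_0$.

The classes bounded at level $k$ form a linear subspace, which proves (1). A positive multiple of $L$ is the Hodge class of a product of the families of Proposition \ref{hodge}, taken with suitable multiplicities. This proves (2).

By \eqref{norm} and convexity, $\|L\|_k\leq3g-3+\frac32n$. The class $f^*L$ is pulled back from $Q_k$ through the fundamental group of each component of $X$, and the sup norm is submultiplicative under cup products. Therefore
\begin{equation}
|\deg f|\int_{\M_{g,n}}L^D=\left|\langle f^*L^D,[X]\rangle\right|\leq\|L\|_k^D\,\|X\|.
\end{equation}
Together with \eqref{half} this proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
The family from Theorem \ref{MT} pulls back to a polarized abelian scheme over $X$ with ample Hodge line bundle. Hence the map from $X$ to the moduli space of polarized abelian varieties contracts no curve, and is finite.

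Choose a K\"ahler form in the Hodge class. It differs by an exact form on $X$ from the pull-back of the invariant K\"ahler form of the Siegel space. The latter has a bounded primitive \cite{Gr2}, and the period map is Lipschitz because $X$ is compact. So the chosen form has a bounded primitive on the universal cover, that is, $X$ is K\"ahler hyperbolic.

Let $\widehat X\to X$ be the covering defined by the kernel of the monodromy. The monodromy group is discrete and $X$ is compact, so the period map from $\widehat X$ to the Siegel space is proper. It has finite fibres. Thus $\widehat X$ is Stein, and so is its universal cover.

Suppose that $X$ is defined over a number field $K$. By spreading out and specializing the abelian scheme, we may assume that it is defined over a finite extension of $K$ and still has an ample Hodge line bundle. We replace $K$ by this extension. For some integer $s$, the abelian scheme extends to a proper model of $X$ over ${\mathcal O}_K[1/s]$. Every point of $X(K)$ is an integral point of this model. It therefore defines an abelian variety over $K$, of fixed dimension and polarization degree, with good reduction outside $s$. By Faltings' theorem \cite{Fa} there are finitely many such polarized abelian varieties. Since the moduli map is finite, so is $X(K)$.
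\end{proof}

\subsection{Weil--Petersson volumes}\label{WP}

The Weil--Petersson form represents the class $2\pi^2\kappa$ \cite{Wo}. Thus the Weil--Petersson volume of ${\mathcal M}_{g,n}$ is
\begin{equation}
V_{g,n}=\frac{(2\pi^2)^D}{D!}\int_{\M_{g,n}}\kappa^D .
\end{equation}
For $n=0$ the denominator in \eqref{sv} is $2D^D$, and we have $D!\geq2(D/e)^D$. Schumacher and Trapani \cite{ST} proved that $V_{g,0}\geq C_0^{-g}(2g)!$ for some constant $C_0$. This gives the following form of the estimate.

\begin{corollary}
There is a constant $C$ with the following property. For every $g\geq2$, every multiple $k$ of $k_0(g,0)$, and every orbifold map $f\colon X\to\M_{g,0}[k]$ from a closed oriented manifold of dimension $6g-6$,
\begin{equation}
\|X\|\geq|\deg f|\,\frac{V_{g,0}}{(2\pi^2e)^{3g-3}}\geq|\deg f|\,C^{-g}\,(2g)!\,.
\end{equation}
\end{corollary}

\appendix
\section{Unipotent representations}\label{AAA}

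The next lemma is the vanishing of Massey products for a surface. Its analogue for Demushkin groups is well known, see \cite{PS}. We include the short proof.

\begin{lemma}\label{unip}
Let $F$ be a closed oriented surface of positive genus, and let $\chi_1,\dots,\chi_N\in H^1(F,\F_2)$ be non-zero classes with $\chi_i\cup\chi_{i+1}=0$. Then there is a homomorphism $u=(u_{ij})_{0\leq i,j\leq N}$ from $\pi_1(F)$ to the unipotent upper triangular matrices over $\F_2$ with $u_{i-1,i}=\chi_i$.
\end{lemma}

\begin{proof}
We regard the entries as $1$-cochains of $\pi_1(F)$. The map $u$ is a homomorphism if and only if, for all $i<j$,
\begin{equation}\label{MC}
du_{ij}=o_{ij},\qquad o_{ij}:=\sum_{i<m<j}u_{im}\cup u_{mj}.
\end{equation}
We solve these equations by induction on $s=j-i$. They hold for $s=1$. Suppose that they hold for $j-i<s$. Then the cochains $o_{ij}$ with $j-i=s$ are cocycles, and we have to make their classes in $H^2(F,\F_2)=\F_2$ vanish. For $s=2$ they vanish by assumption.

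For $s\geq3$ we may add any $1$-cocycle $\eta$ to $u_{i,j-1}$. This preserves the superdiagonal and the equations which are already solved. It changes $o_{ij}$ by $\eta\cup\chi_j$, and among the other cocycles with $j-i=s$ it affects only $o_{i-1,j-1}$. Since $\chi_j\neq0$, Poincar\'e duality provides an $\eta$ which makes the class of $o_{ij}$ zero. We do this successively for $i=N-s,N-s-1,\dots,0$. After that all the classes vanish, and \eqref{MC} can be solved for $j-i=s$.
\end{proof}

\end{document}
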